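\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{mydef}{Definition}
\newcommand{\Q}{\hat Q}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[fission of rotating drops]{Rotating Drops with Two Lobes and Their Fission}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 53C42, 76B45, 35B32}

\begin{abstract}
We consider closed surfaces in ${\bf R}^3$ which bound a rigidly rotating liquid drop held together by surface tension. We prove that the two-lobed family which bifurcates from the oblate axially symmetric drops continues, through embedded surfaces, until it splits into two equal tangent balls, and that it can degenerate in no other way. In particular, one ball can be deformed into two through equilibrium shapes of fixed volume. We show that the neck becomes a catenoid and we find its size.

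The proof rests on a convexity property: each lobe is strictly convex in the hyperbolic metric of the half-space which contains it.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we follow the two-lobed equilibrium shapes of a rotating liquid drop from their first appearance to their fission. The problem goes back to Plateau. A drop which is spun slowly becomes oblate, and Chandrasekhar \cite{C} computed the speed at which its axial symmetry breaks. Brown and Scriven \cite{BS}, and later Heine \cite{He}, traced the bifurcating shapes numerically. They elongate and develop a waist, as is also seen in experiments \cite{HE}. The natural question is whether this family ends by dividing into two drops.

Most rigorous results concern symmetry and stability \cite{W}, \cite{L}, or shapes for which the problem reduces to an ordinary differential equation. These include the tori of \cite{G}, \cite{HM} and the helicoidal and cylindrical drops of Palmer and Perdomo \cite{PP1}, \cite{PP2}. The cylindrical families are followed up to self-contact in \cite{ZZZ}. For slow rotation, equilibria made of spheres and small necks can be produced by gluing, see Kapouleas \cite{K} and also \cite{B}. For charged drops at rest, a two-sphere solution was recently glued in \cite{DFM}, where its connection with the round ball is listed as an open problem. Gluing and local bifurcation describe only the two ends of such a family. Our objective is to control the two-lobed rotating drops in between, where there is neither a small parameter nor a continuous symmetry.

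Let the drop occupy a region $U$ with boundary $\Sigma$, area ${\mathcal A}$ and volume ${\mathcal V}$, and let $R=\sqrt{x^2+y^2}$. With surface tension one, the energy is, as in \cite{PP1},
$${\mathcal E}_{a,\Lambda_0}={\mathcal A}-\frac a2\int_UR^2\,dV+\Lambda_0{\mathcal V},$$
where $a$ is the density times the square of the angular velocity. Let $\nu$ be the outward unit normal and let $A=d\nu$, so that $A=I$ on the unit sphere. Critical points satisfy $\tr A=\frac a2R^2-\Lambda_0$. We will only need $\Lambda_0<0$, and after a dilation the equation becomes
\begin{equation}\label{EL}
\tr A=f:=1+\frac a2R^2 .
\end{equation}
Throughout the paper we write
$$b=\frac a4,\qquad \rho=bR^2,\qquad g=\frac{1+\rho}2,\qquad\hbox{so that}\qquad f=1+2\rho .$$
On an axially symmetric solution which meets the axis, the angle $\beta$ between $\nu$ and the vertical satisfies $\sin\beta=Rg$. So for each $a\ge0$ there is exactly one axially symmetric sphere $S_a$ centered at the origin which solves (\ref{EL}). Its principal curvatures are $g$ along the parallels and $g+\rho$ along the meridians. We call it a {\it spheroid}.

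\begin{mydef}
A {\it symmetric drop} is an embedding $X:S^2\to{\bf R}^3$, taken up to reparametrization, which satisfies (\ref{EL}) for some $a>0$, commutes with the reflections in the three coordinate planes, preserves each octant, and has $\nu_3/z>0$.
\end{mydef}

We use the smooth topology on these surfaces. Our main result is the following.

\begin{thm}\label{main}
There is a number $a_*>0$, determined in Lemma \ref{spheroid}, such that a curve of symmetric drops elongated along the $x$-axis bifurcates from $S_{a_*}$. Let ${\mathcal K}$ be its connected component among the symmetric drops which are not spheroids. We have:

{\bf i.)} For every drop in ${\mathcal K}$, the lobes $\Sigma\cap\{x>0\}$ and $\Sigma\cap\{x<0\}$ are strictly convex in the hyperbolic metric $x^{-2}(dx^2+dy^2+dz^2)$. Moreover $a\le8$.

{\bf ii.)} For every $a_0>0$, the drops in ${\mathcal K}\cup\{S_{a_*}\}$ with $a\ge a_0$ form a compact set of embedded surfaces.

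{\bf iii.)} As $a\to0$, the drops in ${\mathcal K}$ converge to the two tangent spheres of radius $2$ centered at $(\pm2,0,0)$. The convergence is in Hausdorff distance, area and volume, and it is smooth away from the origin. After magnification the neck converges to a catenoid, and the radius of its waist is $(\frac{32}3+o(1))\,a$.

{\bf iv.)} There is a continuous path in ${\mathcal K}$ which issues from $S_{a_*}$ and along which $a\to0$.
\end{thm}

If we follow the spheroids from $S_0$ to $S_{a_*}$, continue along this path, and dilate every drop to the same volume, we get the following.

\begin{cor}
A ball can be deformed continuously into two equal tangent balls through smooth embedded rotating drops of the same volume. For each volume, a two-lobed drop exists at every positive angular velocity below the one at which the bifurcation occurs.
\end{cor}

Bifurcation theory alone would allow the family to become infinitely long, to end in a chain of many spheres, or to touch itself. In Section 3 we show that hyperbolic convexity cannot be lost, which excludes the first two possibilities. A gradient estimate in Section 4 excludes the third. The theorem is proved in Section 5, and the calculations for Section 4 are in the appendix.

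\begin{rem}
The theorem is about equilibria and not about the motion of a breaking drop. We do not claim that the drops are stable, nor that ${\mathcal K}$ is a single arc.
\end{rem}

\section{Second variation}

The second variation of the energy is $-\int_\Sigma\psi L[\psi]\,d\Sigma$, where
$$L=\Delta+P,\qquad P=|A|^2+a\Q,\qquad \Q=x\nu_1+y\nu_2,$$
see \cite{L}, \cite{PP1}. We call a domain in $\Sigma$ {\it stable} if its first Dirichlet eigenvalue for $-L$ is non negative. No volume constraint is imposed. From $\Delta X=-f\nu$ and $\Delta\nu=-|A|^2\nu+\nabla f$ we get, with $\varphi:=x\nu_2-y\nu_1$,
\begin{equation}\label{jac}
L[\nu_1]=ax,\quad L[\nu_2]=ay,\quad L[\nu_3]=0,\quad L[\varphi]=0,\quad L[x\nu_3-z\nu_1]=-axz .
\end{equation}

On a symmetric drop, a smooth function which is odd in one coordinate is divisible by that coordinate. Therefore
$$k=\frac{\nu_1}x,\qquad \ell=\frac{\nu_2}y,\qquad n=\frac{\nu_3}z$$
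are smooth on $\Sigma$, and $\varphi=xy(\ell-k)$. We call $\Gamma=\Sigma\cap\{x=0\}$ the {\it waist}. Along $\Gamma$, the function $k$ is the principal curvature in the $x$ direction. Similar statements hold for $\ell$ and $n$. Let $p_x,p_y,p_z$ be the points of $\Sigma$ on the positive coordinate axes. The principal curvatures there are $(\ell,n)$, $(k,n)$ and $(k,\ell)$ respectively. We will also use the tangent fields
$$Z=x\nabla x+y\nabla y,\qquad \Theta=x\nabla y-y\nabla x .$$
Notice that $|Z|^2=R^2-\Q^2=R^2\nu_3^2+\varphi^2$.

\begin{rem}\label{even}
If $h$ is even in $y$, then $\nabla y\cdot\nabla h/y$ is smooth, and it is non negative at every local minimum of $h$. Indeed, at a minimum on $y=0$ it equals the second derivative of $h$ across that curve. The same is true for $x$ and $z$.
\end{rem}

\begin{lem}\label{basic}
Let $\Sigma$ be a symmetric drop.

{\bf a.)} There holds $n>k$.

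{\bf b.)} If $\ell\ge k$, then either $\Sigma$ is a spheroid or $\ell>k$ everywhere.

{\bf c.)} If the quadrant $\Sigma\cap\{x>0,\,y>0\}$ is stable, in particular if $\ell>k$, then $a\le8$ and ${\mathcal A}\le4{\mathcal V}$.
\end{lem}

\begin{proof}
The domain $\{x>0,\,z>0\}$ is a proper part of a nodal domain of $\nu_3$, so its first eigenvalue is positive. By (\ref{jac}) and the maximum principle, $h=n-k\ge0$. At a zero of $h$, Remark \ref{even} would give $L[xzh]/(xz)\ge0$, but this quotient equals $-a$. This proves (a).

If $\varphi\equiv0$, the drop is a spheroid. Otherwise the leading Taylor term of $\varphi$ at any zero is a harmonic polynomial. Since $xy\varphi\ge0$, there are no zeros with $xy\ne0$, the zeros at $\pm p_z$ have order two, and the remaining ones have order one. This proves (b).

For (c), note that if $\ell>k$, then $\varphi$ is a positive Jacobi field on the quadrant, which is therefore stable. Let ${\mathcal I}=\int_UR^2$ and ${\mathcal N}=\int_\Sigma(\nu_1^2+\nu_2^2)$. As in the virial method of \cite{C}, we test with shears. By symmetry and (\ref{jac}),
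$$0\le-\int_\Sigma x\nu_2\,L[x\nu_2]=\int_\Sigma\nu_2^2|\nabla x|^2-a\int_Ux^2 .$$
Adding the same inequality for $y\nu_1$ gives $a{\mathcal I}\le{\mathcal N}$. Integrating $z\Delta z$ and $X\cdot\Delta X$ gives
\begin{equation}\label{virial}
{\mathcal N}={\mathcal V}+\tfrac a2{\mathcal I},\qquad 2{\mathcal A}=3{\mathcal V}+\tfrac{5a}2{\mathcal I}.
\end{equation}
Hence $a{\mathcal I}\le2{\mathcal V}$, ${\mathcal N}\le2{\mathcal V}$ and ${\mathcal A}\le4{\mathcal V}$. A horizontal section of $U$ of area $S(z)$ has perimeter at least $\sqrt{4\pi S}$ and moment of inertia at least $S^2/2\pi$. The integral of the perimeters is $\int_\Sigma|\nabla z|\le\sqrt{{\mathcal A}{\mathcal N}}$. By H\"older's inequality,
$${\mathcal V}^3\le\Big(\int\sqrt S\,dz\Big)^2\int S^2\,dz\le\tfrac12{\mathcal A}{\mathcal N}{\mathcal I}\le\frac{8}{a}{\mathcal V}^3 .\qedhere$$
\end{proof}

\begin{lem}\label{spheroid}
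The first Dirichlet eigenvalue $\mu(a)$ of $-L$ on the quadrant of $S_a$ has exactly one zero $a_*$, and $\mu'(a_*)<0$. On $S_{a_*}$, the Jacobi fields which are even in $x$, $y$ and $z$ are the multiples of $\phi(\beta)\cos2\vartheta$, where $\vartheta$ is the polar angle and $\phi/R^2>0$.
\end{lem}

\begin{proof}
We have $\mu(0)>0$, and $\mu(a)<0$ for $a>8$ by Lemma \ref{basic}. So for the first claim it is enough to show that $\mu'<0$ at every zero. The first eigenfunction is even in $z$ and has the form $\phi(\beta)\sin2\vartheta$ with $\phi/R^2>0$. Let $\gamma=g/(g+\rho)\in(\frac13,1]$. In the variable $\beta$, the operator $L$ acts on $\phi$ as $(g+\rho)^2{\mathcal L}$, where
$${\mathcal L}[\phi]=\phi''+\phi+(4\gamma-3\gamma^2)(\phi+\phi'\cot\beta)-\frac{4\gamma^2}{\sin^2\beta}\,\phi .$$
Assume $\mu(a)=0$. Let $s$ be the arc length on the upper half of a meridian, and set
$$J=\frac{R\,(\nu_3\phi_s-\phi\,(\nu_3)_s)}{\phi}=\frac{\sin^2\beta\,(\phi+\phi'\cot\beta)}{\gamma\phi}.$$
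Since $L[\nu_3]=0$, we have $(J\phi)_s=4\nu_3\phi/R$. Therefore $J>0$ and
$$R\nu_3J_s=4\cos^2\beta-J\,(J-\gamma^{-1}\sin^2\beta).$$
At the pole $J=2$, and for $\beta<\pi/2$ the right hand side is negative when $J=3$. Thus $0<J\le3$, and away from the poles
$$\sin^2\beta\;(\partial_\gamma{\mathcal L})[\phi]=\gamma\phi\,\big((4-6\gamma)J-8\big)<0 .$$
The relation $\rho g^2=b\sin^2\beta$ shows that $\partial_a\gamma<0$ for fixed $\beta$. So $(\partial_a{\mathcal L})[\phi]>0$, which gives $\mu'(a)<0$.

For the last claim we separate variables. The Fourier modes of order greater than two have only positive eigenvalues, and the only axially symmetric Jacobi fields are the multiples of $\nu_3$, which is odd.
\end{proof}

By the theorem of Crandall and Rabinowitz on bifurcation from a simple eigenvalue \cite{CR}, the symmetric drops near $S_{a_*}$ are the spheroids together with a smooth curve $\Sigma_\varepsilon$ of normal graphs of functions $\varepsilon\phi\cos2\vartheta+O(\varepsilon^2)$ over spheroids. The two halves of this curve differ by the interchange of $x$ and $y$. The half $\varepsilon>0$ is the curve in Theorem \ref{main}.

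\section{Hyperbolic convexity}

On a symmetric drop we define
$$W=A-kI .$$
The shape operator of $\Sigma\cap\{x>0\}$ in the hyperbolic metric is $xW$. Direct differentiation gives
\begin{equation}\label{dW}
W\nabla x=x\nabla k,\qquad W\Theta=x\nabla\big(y(\ell-k)\big).
\end{equation}
By the first equation, the even function $\det W$ vanishes on $\Gamma$. Hence
$$D:=x^{-2}\det W$$
is smooth on $\Sigma$. The next result is a constant rank theorem of the kind introduced in \cite{CF} and \cite{KL}. For Euclidean convexity, the Hessian of $f$ has the wrong sign. The point here is that the term $ax$ in $L[\nu_1]$ compensates for it.

\begin{prop}\label{rank}
If $\ell>k$ and $W\ge0$ hold on a symmetric drop, then $D>0$ everywhere.
\end{prop}

\begin{proof}
We first show that $W$ does not vanish at any point. At such a point $\nabla W=0$, because $W\ge0$. The Codazzi equations then give $\nabla k=0$, and so $aZ=\nabla f=0$. Thus $R\nu_3=\varphi=0$ and the point lies on a coordinate axis. But there $\ell-k$ or $n-k$ is an eigenvalue of $W$, and both are positive.

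Let $w_1\le w_2$ be the eigenvalues of $W$, and let $\kappa_i=k+w_i$. Near the zero set of $w_1$, which contains $\Gamma$, the eigenvalues are distinct and smooth. Let $\partial_1,\partial_2$ be the derivatives along unit eigenvectors. Simons' identity $\Delta A=\nabla^2f+fA^2-|A|^2A$ reads
$$\Delta A=a(I-\nabla z\otimes\nabla z)+fA^2-PA .$$
Using the Codazzi equations, we get
$$\Delta\kappa_1=a-a(\partial_1z)^2+f\kappa_1^2-P\kappa_1-\frac{2\big((\partial_2\kappa_1)^2+(\partial_1\kappa_2)^2\big)}{w_2-w_1}.$$
On the other hand, $L[xk]=ax$ and (\ref{dW}) give
$$\Delta k=a+fk^2-Pk-\frac2{x^2}\big(w_1(\partial_1x)^2+w_2(\partial_2x)^2\big).$$
We subtract, and use $\partial_2\kappa_1=\partial_2w_1+w_2\,\partial_2x/x$ and $0<w_2-w_1\le w_2$. The constant terms cancel, and so do the terms in $w_2(\partial_2x)^2$. For some constant $c>0$ we obtain, where $x>0$,
\begin{equation}\label{w1}
{\mathcal M}[w_1]:=\Delta w_1+\frac{4\,\partial_2x}{x}\,\partial_2w_1-\Big(\frac2{x^2}+c\Big)w_1\le-a(\partial_1z)^2 .
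\end{equation}

Suppose that $w_1$ vanishes at a point with $x>0$. By the strong maximum principle it vanishes on the whole lobe, and then (\ref{w1}) shows that the null direction of $W$ is horizontal. At $p_x$, however, the horizontal direction has eigenvalue $\ell-k>0$. Therefore $w_1>0$ for $x>0$.

Near $\Gamma$ we have $\partial_2x=O(x)$ by (\ref{dW}), and also $|\nabla x|^2=1+O(x^2)$ and $\Delta x=O(x)$. So ${\mathcal M}[x^2+x^3]=4x+O(x^2)$, which is positive in a thin collar of $\Gamma$ in the lobe. By the maximum principle, $w_1$ dominates a positive multiple of $x^2+x^3$ in this collar. This gives $D>0$ on $\Gamma$.
\end{proof}

\section{Embeddedness}

A hyperbolically convex lobe could still touch the plane $x=0$, and hence the other lobe, at a point off the waist. To prevent this we keep $\ell$ positive. Since $L[\nu_2]=ay$ has the wrong sign for the maximum principle, we need a quantitative bound, and we use one which is an equality on the spheroids. Set
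$$\zeta=\frac\varphi y=x\ell-\nu_1,\qquad G=\ell+\sigma(\rho)\,\zeta-g,$$
where $\sigma$ is the convex $C^1$ function
\begin{equation}\label{sigma}
\sigma(\rho)=\tfrac12-\tfrac16\rho\quad\hbox{for }\rho\le\tfrac74,\qquad
\sigma(\rho)=\tfrac1{30}\big(\tfrac{17}4-\rho\big)_+^2\quad\hbox{for }\rho\ge\tfrac74 .
\end{equation}
Since $0\le\sigma\le\frac12$, the inequality $G\ge0$ on $\{x\ge0\}$ implies
\begin{equation}\label{lpos}
(1+\sigma|x|)\,\ell\ge g-\sigma\ge\rho/2\qquad\hbox{on }\Sigma .
\end{equation}
Functions of the position and the normal are used in a similar way in the $P$-function method \cite{PaP}. The following two lemmas are proved in the appendix.

\begin{lem}\label{touch}
Let $\Sigma$ be a symmetric drop with $\ell>k$, and define $G$ using any smooth function $\sigma(\rho)$. Suppose that $G$ has a local minimum with value zero at a point where $x>0$, $\ell>0$, $\sigma\ge0$, $\theta:=-2\sigma'\ge0$ and $\sigma''\ge0$. At this point set
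$$\xi=bx,\qquad q=b\Q,\qquad M=\theta(f+2\ell)-3\sigma,\qquad N=(1+\sigma x)^2-(g^2-\sigma^2)y^2 .$$
Then $N>0$, $\tau:=\nu_3^2/N\le(1+\sigma x)^{-2}$, and $E\le0$, where
$$E=E_0+b(\nu_1+3\theta-4\rho\sigma'')-Mq-2\theta(2\sigma-\theta\rho)_+(\xi+\sigma\rho)\tau,$$
$$E_0=\begin{cases}\sigma\big(\frac12+\rho+\frac32\rho^2\big)-\min\{\frac\sigma2,\,2\theta g\rho\}+\frac12(1+3\rho)\xi&\hbox{if }q\ge0,\\[1mm]
\frac12\sigma f^2+\frac12f\xi&\hbox{if }q<0.\end{cases}$$
\end{lem}

\begin{lem}\label{sign}
Suppose, in the situation of Lemma \ref{touch}, that $\sigma$ agrees near the point with $\frac12-\frac16\rho$ if $\rho<\frac74$, with $\frac1{30}(\frac{17}4-\rho)^2$ if $\frac74\le\rho\le\frac{17}4$, and with $0$ if $\rho>\frac{17}4$. Then $E>0$. Hence no such point exists.
\end{lem}

\begin{prop}\label{barrier}
Let $\Sigma$ be a symmetric drop with $\ell>k$, and let $\sigma$ be given by (\ref{sigma}). If $G\ge0$ on $\{x\ge0\}$, or if $k>0$ on $\Sigma$, then $G>0$ on $\{x\ge0\}$.
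\end{prop}

\begin{proof}
We begin with the waist, where $G=\ell-g$. At $p_z$ we have $k+\ell=2g$, so $\ell>g$. On the arc of $\Gamma$ from $p_z$ to $p_y$ we can use $y$ as a parameter, and $d\nu_2/dy=f-k$. Therefore
$$\frac d{dy}\big(y^2(\ell-g)\big)=y(\ell-k)>0,$$
and $\ell>g$ on all of $\Gamma$.

Assume $G\ge0$. A zero of $G$ is then a minimum with $x>0$, and $\ell>0$ there by (\ref{lpos}). If $\rho=\frac74$ or $\rho=\frac{17}4$ at this point, we replace $\sigma$ by the larger function $\frac1{30}(\frac{17}4-\rho)^2$. Since $\zeta>0$, the point is still a minimum with value zero. In all cases we contradict Lemma \ref{sign}.

Now assume $k>0$. It is enough to show that $\ell>g$. The function $(\ell-g)/\zeta$ on $\{x>0\}$ tends to $+\infty$ at $\Gamma$. Suppose that its minimum is $-\sigma_0\le0$, and apply Lemma \ref{touch} with the constant $\sigma_0$ in place of $\sigma$. Here $\theta=0$, $M\le0$, $\nu_1>0$ and $q>0$, so $E>0$. This is a contradiction.
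\end{proof}

\section{The two-lobed family}

\begin{mydef}
We denote by ${\mathcal C}$ the set of symmetric drops for which $\ell>k$ and $D>0$ hold on $\Sigma$, and $G>0$ holds on $\{x\ge0\}$.
\end{mydef}

This is an open set of symmetric drops. Since $W$ has the positive eigenvalue $\ell-k$ at $p_x$, every drop in ${\mathcal C}$ has $W>0$ for $x\ne0$. In particular, its principal curvatures satisfy
\begin{equation}\label{curv}
-\frac1{|x|}\le\kappa_i\le f+\frac1{|x|}.
\end{equation}

\begin{lem}\label{start}
For small $\varepsilon>0$, the drop $\Sigma_\varepsilon$ belongs to ${\mathcal C}$.
\end{lem}

\begin{proof}
On a spheroid we have $k=\ell=g$ and $W\Theta=0$, and the other eigenvalue of $W$ is $\rho$. So $\ell-k$ and $D$ vanish identically. Let a dot denote $d/d\varepsilon$ at $\varepsilon=0$. Then $\dot\varphi=-\partial_\vartheta(\phi\cos2\vartheta)=2\phi\sin2\vartheta$, that is,
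$$\dot\ell-\dot k=4\phi/R^2>0 .$$
By (\ref{dW}), $\dot W(\Theta,\Theta)=x\,\partial_\vartheta\big(y(\dot\ell-\dot k)\big)=x^2(\dot\ell-\dot k)$. Since $|\Theta|=R$, this gives $\dot D=b(\dot\ell-\dot k)$, first away from the poles and then everywhere by continuity. Hence $\ell>k>0$ and $D>0$ for small $\varepsilon>0$, and Proposition \ref{barrier} gives $G>0$.
\end{proof}

\begin{lem}\label{bounded}
The drops in ${\mathcal C}$ lie in a fixed ball. Their areas and their integrals $\int_\Sigma|A|^2$ are bounded above, and their volumes are bounded away from zero.
\end{lem}

\begin{proof}
Since $\varphi>0$ in the quadrant, $R$ increases along the equator from $p_y$ to $p_x$. So the maximum of $R$ is $|p_x|$. By (\ref{lpos}), the maximum of $z$ is attained on $y=0$. Along this curve $|X|$ increases from $p_z$ to $p_x$, because $x\nu_3-z\nu_1>0$. For the first claim it is therefore enough to bound $|p_x|$.

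Suppose that $|p_x|\to\infty$ along a sequence. We translate $p_x$ to the origin and dilate by $f(p_x)\ge1$. Since $|d\log f|\le2/R$, the new right hand side of (\ref{EL}) converges to $1$ on compact sets. By (\ref{curv}), a subsequence converges smoothly to a complete immersed surface with $A\ge0$ and $\tr A=1$. Such a surface is a sphere or a circular cylinder \cite{KO}. It is not a sphere, since the drops are connected and their diameters diverge. By symmetry, the axis of the cylinder is parallel to the $y$-axis or to the $z$-axis. The parts $y>0$ and $z>0$ of the limit are stable for $\Delta+1$, because $\varphi$ and $\nu_3$ are positive Jacobi fields on the corresponding parts of the lobes. One of these parts is a half-infinite cylinder, which is not stable. This is a contradiction.

The remaining claims follow from $a\le8$, ${\mathcal A}\le4{\mathcal V}$, the isoperimetric inequality and the Gauss--Bonnet formula $\int|A|^2=\int f^2-8\pi$.
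\end{proof}

\begin{prop}\label{compact}
Let $\Sigma_j\in{\mathcal C}$ and assume that $a_j\to a$. If $a>0$, a subsequence converges smoothly to a drop in ${\mathcal C}$ or to $S_{a_*}$. If $a=0$, the sequence converges as described in part (iii) of Theorem \ref{main}.
\end{prop}

\begin{proof}
After passing to a subsequence, one of the following two cases occurs. We will see that $a>0$ in the first and $a=0$ in the second.

{\bf Case I: $\max|A|$ is bounded.} By Lemma \ref{bounded} and elliptic estimates, a subsequence converges smoothly to an immersed sphere $\Sigma$ which satisfies (\ref{EL}) and has the three symmetries. Suppose first that $\Sigma$ is a spheroid. By Hopf's theorem this is necessarily so if $a=0$. The normalized functions $\varphi_j$ subconverge to a nonzero Jacobi field, which is non negative on the quadrant and zero on its boundary. Then $\mu(a)=0$, so $a=a_*$.

Now suppose that $\Sigma$ is not a spheroid, so that $a>0$. On the upper hemisphere $\nu_3\ge0$. By the strong maximum principle and the boundary point lemma, $\nu_3$ is positive there and vanishes simply on the equator. The non negative functions $y$ and $z$ are superharmonic on their respective open hemispheres, so they are positive there. By (\ref{lpos}), $\nu_2>0$ where $y>0$.

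Consider the projection of the positive octant of $S^2$ to the $(x,y)$-plane. It is a local diffeomorphism in the interior. Since $\nu_3>0$, two sides of the octant go injectively onto segments of the positive axes. Since $\nu_2>0$, the third side goes injectively onto a graph over the $x$-axis which joins their ends and has $y>0$ in between. So the boundary goes to a Jordan curve, and by degree the projection is injective. It follows that $\Sigma$ is embedded and is a symmetric drop. It satisfies $\ell\ge k$, $W\ge0$, and $G\ge0$ for $x\ge0$. Lemma \ref{basic} and Propositions \ref{rank} and \ref{barrier} now give $\Sigma\in{\mathcal C}$.

{\bf Case II: $\max|A|\to\infty$.} We dilate by $\max|A|$ about a point of the closed positive octant where the maximum is attained. A subsequence converges smoothly to a complete minimal surface which is not flat. As a limit of embedded spheres it is embedded and has genus zero, and by Lemma \ref{bounded} it has finite total curvature. By the theorem of L\'opez and Ros \cite{LR}, the only such surface is the catenoid.

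If the plane $x=0$ went to infinity in this process, (\ref{curv}) would give $A\ge0$ in the limit. If $y=0$ or $z=0$ did, we would get $\nu_2\ge0$ or $\nu_3\ge0$. None of these holds on a catenoid. So the three planes remain, and the catenoid, which crosses every plane, is symmetric about them. On a catenoid, the product of the axial coordinate with the same component of the normal has the opposite sign from the other two such products. Since $y\nu_2\ge0$ and $z\nu_3\ge0$, the axis is the $x$-axis. The magnified curves $\Gamma_j$ are connected, so they converge to the waist of the catenoid. Thus $\Gamma_j$ is asymptotic to a circle about the origin of radius $r_j\to0$.

We integrate $\Delta x=-f\nu_1$ over the lobe and use the divergence theorem. This gives the balance of forces
\begin{equation}\label{force}
a_j\int_{U_j\cap\{x>0\}}x\,dV={\rm length}(\Gamma_j)-\int_{U_j\cap\{x=0\}}f=2\pi r_j\,(1+o(1)).
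\end{equation}
By Lemma \ref{bounded} the integral on the left is bounded away from zero. Hence $a=0$.

We now use Theorem 1.1 of Ciraolo and Maggi \cite{CM}, in the following form. Suppose that smooth connected domains in a fixed ball have bounded area, that $\tr A\to1$ uniformly and that $2{\mathcal A}/3{\mathcal V}\to1$. Then a subsequence converges to a finite union of disjoint open balls of radius $2$. The convergence is in $L^1$, in area and in the Hausdorff distance of the boundaries. By (\ref{virial}), this applies to $U_j$.

Every line parallel to the $y$-axis or the $z$-axis meets $U_j$ in a symmetric interval, so the centers of the balls are on the $x$-axis. Since $\Sigma_j$ is connected, the balls form a chain, whose ends are the limits of $\pm p_x$. By (\ref{curv}) and the convergence of the areas, the convergence is smooth and has multiplicity one where $x\ne0$. If two balls touched at a point with $x\ne0$, then $\Sigma_j$ would cross the $x$-axis near that point, whereas it meets this axis only at $\pm p_x$. Finally, the origin is on the boundary of the limit, since $\Gamma_j$ shrinks to it. So there are exactly two balls, tangent at the origin. The integral on the left of (\ref{force}) tends to $64\pi/3$, and therefore $r_j/a_j\to32/3$. As the limit does not depend on the subsequence, the proof is complete.
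\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each symmetric drop has a unique conformal parametrization which commutes with the reflections and preserves the octants. It is a zero of
$${\mathcal F}(a,X)=\Delta_0X+f(X)\,X_u\times X_v,$$
where $\Delta_0$ is the Laplacian of the round sphere and $X_u,X_v$ are the derivatives in an oriented orthonormal frame. We consider ${\mathcal F}$ for $a>0$ on the $C^{2,\alpha}$ maps which commute with the reflections. It is a polynomial map, and $(\Delta_0-1)^{-1}{\mathcal F}$ is a compact perturbation of the identity. The Hopf differential of a zero of ${\mathcal F}$ is holomorphic, hence zero. So all zeros near a symmetric drop are symmetric drops.

We check that the Leray--Schauder index of $S_a$ changes at $a_*$. For a variation $\psi\nu+V$, with $V$ tangent, let $h$ be the trace free part of the variation of the metric. The tangential part of the linearization of ${\mathcal F}$ is a nonzero multiple of ${\rm div}\,h$. The normal part is a positive multiple of $L[\psi]$, plus a term linear in $h$. The sphere has no holomorphic quadratic differentials, and no conformal Killing field is invariant under the three reflections. Therefore $(\psi,V)\mapsto(\psi,h)$ and $h\mapsto{\rm div}\,h$ are isomorphisms in our symmetry class. In the variables $(\psi,h)$ the linearization is triangular, with one invertible block and one block equivalent to $L$. By Lemma \ref{spheroid}, the index changes.

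Call a zero of ${\mathcal F}$ nontrivial if it is not one of the $S_a$. By Proposition \ref{compact}, ${\mathcal C}$ is both open and closed among the nontrivial zeros. By Lemma \ref{start}, ${\mathcal K}$ is a component of ${\mathcal C}$. Parts (i), (ii) and (iii) now follow from Lemma \ref{basic} and Proposition \ref{compact}.

By the Lyapunov--Schmidt reduction, the zero set of ${\mathcal F}$ is locally homeomorphic to a finite dimensional real analytic set. So it is locally path connected \cite{Lo}. Let ${\mathcal K}'$ be obtained from ${\mathcal K}$ by interchanging $x$ and $y$. Then ${\mathcal K}\cup\{S_{a_*}\}\cup{\mathcal K}'$ is the component of $S_{a_*}$ in the closure of the nontrivial zeros. Rabinowitz's theorem \cite{R} states that, when the index changes, this component either is not compact or contains a second trivial zero. The latter does not happen. Hence ${\mathcal K}^*={\mathcal K}\cup\{S_{a_*}\}$ is not compact.

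The sets ${\mathcal K}^*\cap\{a\ge1/i\}$, $i=1,2,\dots$, form a compact exhaustion of ${\mathcal K}^*$. Since ${\mathcal K}^*$ is connected and locally connected, only finitely many components of the complement of one of these sets are not contained in the next. So we can choose nested components $O_i$ of ${\mathcal K}^*\cap\{a<1/i\}$ on each of which $\inf a=0$. They are path connected. We pick a point in each $O_i$, join $S_{a_*}$ to the first one, and join the $i$-th to the next inside $O_i$. Discarding the part of this path before its last visit to $S_{a_*}$, we get (iv).
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{touch}}
Let ${\mathcal D}=\Delta+2y^{-1}\nabla y\cdot\nabla$. By Remark \ref{even}, ${\mathcal D}G\ge0$ at the minimum, so it is enough to show that $-{\mathcal D}G\ge\zeta E$. From (\ref{jac}),
$${\mathcal D}\ell=a-(P-f\ell)\ell,\qquad{\mathcal D}\zeta=-(P-f\ell)\zeta,\qquad{\mathcal D}(R^2/2)=3+\nu_3^2-(f+2\ell)\Q .$$
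From now on we compute at the minimum. Set
$$B=A-\ell I,\quad s=\sigma\zeta=g-\ell,\quad \delta=\tr B=\rho+2s,$$
$$\epsilon=b(1+\theta\zeta),\quad j=\theta\rho\zeta,\quad m=x+\sigma R^2 .$$
Then $\epsilon R^2=\rho+j$, $q=\ell\rho-\xi\zeta$ and $m\zeta=gR^2-\Q$. Also $P-f\ell=\delta(\ell+\delta)-2\det B+4q$. Therefore
\begin{equation}\label{DG}
\begin{aligned}
-{\mathcal D}G={}&g\big(\delta(\ell+\delta)-2\det B+4q\big)-4b+\epsilon\big(3+\nu_3^2-(f+2\ell)\Q\big)\\
&+2\theta b\,Z\cdot\nabla\zeta-4b^2\sigma''|Z|^2\zeta .
\end{aligned}
\end{equation}

The condition $\nabla G=0$ determines $B$. It reads $\nabla\ell+\sigma\nabla\zeta=\epsilon Z$. As in (\ref{dW}) we have $B\nabla y=y\nabla\ell$ and $B\Theta=y\nabla\zeta$, and so
$$BY=\epsilon yZ,\qquad Y:=\nabla y+\sigma\Theta .$$
The vector $Y$ is the tangential part of the horizontal vector $(-\sigma y,1+\sigma x,0)$, whose normal component is $gy$. Hence $|Y|^2=N\ge(1+\sigma x)^2\nu_3^2$. If $N=0$, then $y\ne0$ and $Z=0$, which is impossible because $|Z|^2=R^2\nu_3^2+y^2\zeta^2$. This proves the claims about $N$ and $\tau$.

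Let $t=B(Y,Y)/N=\epsilon y^2(1-g\Q)/N$. We have $N\det B=\delta B(Y,Y)-|BY|^2$ and $|Z|^2=R^2(1-g\Q)+m\zeta\Q$. It follows that
\begin{equation}\label{det}
\det B\le t(\delta-t),\qquad \det B=t(\delta-\rho-j)-\epsilon^2y^2m\zeta\Q/N .
\end{equation}
Next we claim that
\begin{equation}\label{cross}
Z\cdot\nabla\zeta=-(2s-j)\,m\tau-t\zeta\Q .
\end{equation}
If $y\ne0$, we use the following identity for a symmetric form on a plane:
$$N\,B(\Theta,Z)=B(Y,\Theta)\,Y\cdot Z+B(Y,Z)\,Y\cdot\Theta-B(Y,Y)\,\Theta\cdot Z+\delta\,(Y\wedge\Theta)(Y\wedge Z).$$
The first and third terms cancel. Moreover $Y\cdot\Theta=m-gy^2\zeta$ and $(Y\wedge\Theta)(Y\wedge Z)=-ym\nu_3^2$. So $N\,Z\cdot\nabla\zeta=\epsilon|Z|^2(m-gy^2\zeta)-\delta m\nu_3^2$. Since $m\zeta-g|Z|^2=-\Q(1-g\Q)$, this is (\ref{cross}). If $y=0$, then $t=0$ and $B\nabla x=\delta\nabla x$. Differentiating $\zeta=x\ell-\nu_1$ gives $(1+\sigma x)\nabla\zeta=(\epsilon x^2-\delta)\nabla x$, and (\ref{cross}) follows again.

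We insert (\ref{cross}) in (\ref{DG}), and use the relations
$$b(1-\nu_3^2)=\ell^2\rho-\zeta(\ell\xi+b\nu_1),\qquad \ell(\xi+\sigma\rho)=g\xi+\sigma q,$$
$$g\delta(\ell+\delta)-\ell^2\rho+\ell\rho(1-2\ell)=s\,(3\rho\ell+\rho^2+2g^2+4g\rho+2gs).$$
With $T:=2g\det B+2\theta\zeta qt$, the result is
\begin{equation}\label{exact}
\begin{aligned}
-\frac{{\mathcal D}G}\zeta={}&\sigma(\rho^2+2g^2+4g\rho+2gs)+\tfrac12(1+3\rho)\xi-\frac T\zeta-Mq\\
&+b\big(\nu_1+3\theta+\theta\nu_3^2-4b\sigma''|Z|^2\big)-2\theta(2\sigma-\theta\rho)(\xi+\sigma\rho)\tau .
\end{aligned}
\end{equation}
Since $b|Z|^2\le\rho$, it only remains to bound $T$.

Let $q\ge0$. If $t\le0$, then $T\le0$ by (\ref{det}). If $t>0$, then (\ref{det}) and $q\le\ell\rho$ give
$$T\le2gt\,\big(c-(t-\rho-j)_+\big),\qquad c=\frac{s(2g-j)}g\le2s .$$
So either $T\le0$, or $c>0$ and
$$T\le2g\big((\rho+j)c+\tfrac14c^2\big)\le4g\rho s+2gs^2+2sj(1-j).$$
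We have $j(1-j)\le\min\{\frac14,j\}$ and $\sigma j=\theta\rho s\le\theta\rho g$. Thus in all cases
$$T/\zeta\le\sigma(4g\rho+2gs)+\min\{\sigma/2,\,2\theta g\rho\}.$$

Let $q<0$. Then $t\ge0$, so $T\le2g\det B\le g\delta^2/2$. Also $g\rho=q+\zeta(\xi+\sigma\rho)<\zeta(\xi+\sigma\rho)$. Hence
$$T/\zeta\le\tfrac12\rho(\xi+\sigma\rho)+\sigma(2g\rho+2gs).$$
Substituting these bounds in (\ref{exact}) gives $-{\mathcal D}G\ge\zeta E$. \qed

\subsection{Proof of Lemma \ref{sign}}
By Lemma \ref{basic} we have $b\le2$, so $\xi\le\sqrt{2\rho}$. Also $0<\ell\le g$ and $\theta\le\frac13$. Write $M=M_0+2\theta\ell$ with $M_0=\theta f-3\sigma$. We have $q=\xi\nu_1+b\nu_2^2/\ell$ and $(1+\sigma x)\ell\ge g-\sigma$. So for every $\kappa\ge0$ with $M_0\le\kappa(g-\sigma)$,
\begin{equation}\label{Mq}
Mq\le M\xi\nu_1+\kappa\sigma\xi+(\tfrac23+\kappa)\,b\,(1-\nu_1^2).
\end{equation}
We will combine this with the inequality $\nu_1-c(1-\nu_1^2)\ge-c-\frac1{4c}$, which holds for $c>0$.

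{\bf Case I: $\rho\ge\frac74$.} Here $g\ge\frac{11}8$, $\sigma\le\frac5{24}$ and $R^2\ge\frac78$. If $x\le0.46$, then $N>0$ would give $y^2<0.651$ and $R^2<0.87$. Therefore $x>0.46$. If $\rho>\frac{17}4$, then $E\ge b(\frac12xf-1)>0$.

Now let $d=\frac{17}4-\rho\in[0,\frac52]$. Then
$$2\sigma\le\theta\rho,\qquad 3\theta-4\rho\sigma''=1.7-\tfrac23\rho,\qquad M_0=\tfrac1{30}\,d\,(38-11d)\in[0,1.1],\qquad 2\theta g\le1 .$$
In particular $0\le M\le2.1$. If $q<0$, we get
$$E/b\ge0.46\,(\tfrac12+\rho)+0.7-\tfrac23\rho>0 .$$
If $q\ge0$, we use (\ref{Mq}) with $\kappa=1$:
$$E/b\ge x\big(\tfrac7{24}+\tfrac32\rho-2.1\,(\nu_1)_+\big)+\nu_1-\tfrac53(1-\nu_1^2)+1.7-\tfrac23\rho .$$
The coefficient of $x$ is positive, so we may replace $x$ by $0.46$. Since $0.46\cdot2.1<1$,
$$E/b\ge0.46\,\big(\tfrac7{24}+\tfrac32\rho\big)-\tfrac53-\tfrac3{20}+1.7-\tfrac23\rho>0 .$$

In the remaining two cases, $\theta=\frac13$, $\sigma''=0$, $M_0=\frac76(\rho-1)$, $g-\sigma=\frac23\rho$ and $2\sigma-\theta\rho=1-\frac23\rho$.

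{\bf Case II: $\rho<\frac74$ and $q\ge0$.} Since $\tau\le1$,
\begin{equation}\label{II}
E\ge\Phi(\rho)+\big(\tfrac32\rho-\tfrac16\big)\xi+b(1+\nu_1)-Mq,\qquad
\Phi=\sigma\rho\,\Big(1+\tfrac32\rho-\tfrac23\big(1-\tfrac23\rho\big)_+\Big).
\end{equation}
The function $\Phi$ is positive and increasing on $(0,\frac74]$. Suppose $M\le0$. If $\rho\ge\frac19$, then (\ref{II}) gives $E>0$. If $\rho\le\frac19$, we use the other term of the minimum in $E_0$ and obtain
$$E\ge\tfrac12\sigma-\tfrac23g\rho-\tfrac16\xi\ge0.24-0.05-0.08>0 .$$

Suppose $M>0$. Since $M\le\frac32\rho-\frac56$, we have $\rho>\frac59$. We use (\ref{Mq}) with $\kappa=\frac74(1-1/\rho)_+\le\frac34$. The total coefficient of $\xi$ in (\ref{II}) is then at least $\frac23-\frac38>0$, and so
$$E\ge\Phi(\rho)-\Psi(\rho),\qquad \Psi=\frac{2(\kappa+\frac16)^2}{\kappa+\frac23}.$$
The function $\Psi$ is non decreasing, and the following table shows that $E>0$.

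\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
range of $\rho$&$[5/9,1]$&$[1,5/4]$&$[5/4,3/2]$&$[3/2,7/4]$\\ \hline
$\Phi$ at the left end is at least&$0.31$&$0.75$&$1.00$&$1.21$\\
$\Psi$ at the right end is at most&$0.09$&$0.53$&$0.90$&$1.19$\\ \hline
\end{tabular}
\end{center}

{\bf Case III: $\rho<\frac74$ and $q<0$.} Now $w:=-\nu_1>0$ and $|q|\le\xi w$. Therefore
$$E\ge\sigma\big(\tfrac12+\tfrac43\rho+2\rho^2\big)+\xi\big(\tfrac12+\rho-\tfrac76(1-\rho)_+w-\tfrac23\tau\big).$$
Let $\rho\ge\frac13$. The first term is increasing in $\rho$, so it is at least $\frac{14}{27}$. The second is at least $-\sqrt{2\rho}\,(\frac43-\frac{13}6\rho)_+\ge-\frac12$. Hence $E>0$.

Finally let $\rho\le\frac13$. We write $\tau=\nu_3^2+(1-N)\tau$, and use $1-N\le(g^2-\sigma^2)y^2$ and $\tau\le1/(4\sigma x)$. This gives
$$\xi\tau\le\xi(1-w^2)+\frac{\rho\,(g^2-\sigma^2)}{4\sigma}\le\xi(1-w^2)+\tfrac12\rho^2 .$$
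We have $\sigma(\frac12+\frac43\rho+2\rho^2)-\frac13\rho^2\ge\frac14$. Minimizing in $w$, and using $(1-\rho)^2\le1-\frac53\rho$, we arrive at
$$E\ge\tfrac14+\xi\big(\rho-\tfrac16-\tfrac{49}{96}(1-\rho)^2\big)\ge\tfrac14-\sqrt{2\rho}\,(0.68-1.85\rho)\ge\tfrac14-0.23>0 .$$
This finishes the proof. \qed

\end{document}
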